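\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SDiff}{SDiff}
\numberwithin{equation}{section}

\begin{document}

\title[The two-point problem for the Euler equations]{Arnold's two-point problem for H\"older continuous Euler flows}
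\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of joining two given configurations of an ideal incompressible fluid on the torus $\T^d$, $d\geq2$, by a solution of the Euler equations. For every $\beta<1/3$ we prove that each volume-preserving diffeomorphism isotopic to the identity is exactly the time-one map of an energy-conserving $C^\beta$ weak solution. The flow consists of bi-H\"older homeomorphisms and is determined by the velocity within its regularity class. Up to a scalar factor and a constant drift, one and the same shear flow serves as initial velocity for all targets. Earlier existence results for general targets use generalized flows, in which particles may split.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the two-point boundary value problem for the incompressible Euler equations
\begin{equation}\label{e:euler}
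\left\{\begin{aligned}
\partial_tv+\dv(v\otimes v)+\nabla p&=0 &&\text{in }\T^d\times(0,T),\\
\dv v&=0 &&\text{in }\T^d\times(0,T),\\
\partial_tX_t&=v(X_t,t) &&\text{in }\T^d\times(0,T),\\
X_0=\id,\qquad X_T&=g &&\text{in }\T^d,
\end{aligned}\right.
\end{equation}
where $d\geq2$. The datum is the final configuration $g$, and the initial velocity is one of the unknowns. We take $g$ in the group $\SDiff_0(\T^d)$ of diffeomorphisms which are joined to the identity by a smooth volume-preserving isotopy.

Arnold \cite{Ar} observed that solutions of the Euler equations are geodesics of this group for the $L^2$ metric. Thus \eqref{e:euler} asks whether any two configurations are joined by a geodesic. No Hopf--Rinow theorem is available here, and the question is a long-standing one in geometric hydrodynamics; see \cite{AK,KMS}. We answer it in the class of H\"older continuous weak solutions, which is the setting of Onsager's conjecture. We write $\av{\cdot}$ for the spatial average.

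\begin{definition}\label{d:lag}
A \emph{Lagrangian solution of class $(\beta,\sigma)$} on $[0,T]$ is a pair $(v,X)$ such that
\begin{itemize}
\item $v\in C([0,T];C^\beta(\T^d))$ is a weak solution of the Euler equations;
\item each $X_t$ is a volume-preserving homeomorphism of $\T^d$, and $X^{\pm1}-\id\in C([0,T];C^\sigma(\T^d))$;
\item $X_t(x)=x+\int_0^tv(X_s(x),s)\,ds$ for every $x$ and $t$.
\end{itemize}
\end{definition}

\begin{theorem}\label{t:main}
Let $d\geq2$, $0<\beta<1/3$ and $0<\sigma<1-2\beta$. For every $g\in\SDiff_0(\T^d)$ and every sufficiently large $E$ there is a Lagrangian solution of class $(\beta,\sigma)$ on $[0,1]$ with
\[
X_1=g,\qquad \av{|v(t)|^2}=E\quad\text{for all }t\in[0,1].
\]
\end{theorem}

This follows from a more precise statement, in which the initial velocity does not depend on the target and the whole motion is prescribed approximately.

\begin{theorem}\label{t:universal}
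Let $d,\beta,\sigma$ be as above and let $\eta>0$. There are $c>0$ and a nonzero shear flow $v_*=(f(x_2),0,\dots,0)\in C^\beta(\T^d)$ of zero mean with the following property.

Let $(\Phi_s)_{s\in[0,1]}$ be a smooth volume-preserving isotopy with $\Phi_0=\id$, whose velocity has zero mean for all $s$ and vanishes for $s=0,1$. Then for every sufficiently large $T$, and every $e\in C^1([0,T])$ with $e(0)=\av{|v_*|^2}$ and $|e-e(0)|+|e'|\leq c$, there is a Lagrangian solution of class $(\beta,\sigma)$ on $[0,T]$ with
\[
v(0)=v_*,\qquad X_T=\Phi_1,\qquad \av{|v(t)|^2}=e(t),\qquad \sup_{x,t}|X_t(x)-\Phi_{t/T}(x)|\leq\eta .
\]
If $e(T)=e(0)$, then also $v(T)=v_*$.
\end{theorem}

The field $v_*$ is itself a stationary solution. Since the solutions with constant energy return to $v_*$, they can be concatenated. Hence a single energy-conserving flow passes exactly through any prescribed sequence of configurations of the form $\Phi_1$. For non-constant $e$ the range of $\beta$ cannot extend beyond $1/3$, by \cite{CET}.

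A H\"older continuous field may have many flows, so one has to ask whether the condition $X_T=g$ is a property of $v$. In our class it is.

\begin{proposition}\label{p:unique}
If $(v,X)$ and $(v,X')$ are Lagrangian solutions of class $(\beta,\sigma)$ with $\beta+2\sigma>1$, then $X=X'$.
\end{proposition}

The conditions $\beta+2\sigma>1$ and $\sigma<1-2\beta$ are compatible precisely when $\beta<1/3$. We do not claim that individual trajectories are unique, nor that our solutions minimize the action. The problem for smooth solutions is not decided here.

The first result on \eqref{e:euler} is due to Ebin and Marsden \cite{EM}, who solved it for $g$ close to the identity in a high Sobolev norm. For general $g$ the natural approach is to minimize the action, but Shnirelman \cite{Sh} showed that in the three-dimensional cube the minimum need not be attained. This led Brenier \cite{Br89,Br99} to generalized flows; see also \cite{AF}. These are probability measures on paths. In general they are not induced by maps, and they do not provide a velocity field solving the Euler equations. In control theory, approximate results for the flow map are known when a boundary control or an external force is available \cite{GH,Ne}.

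On the Eulerian side, convex integration \cite{DS09,DS13} produces $C^\beta$ solutions for all $\beta<1/3$, in three dimensions by Isett \cite{Is} and with prescribed energy by \cite{BDSV}, and in two dimensions by Giri and Radu \cite{GR}; see also \cite{DLY}. Daneri, Runa and Sz\'ekelyhidi \cite{DRS}, building on \cite{Da,DaSz}, showed in three dimensions that initial data with infinitely many admissible solutions of this regularity are dense in $L^2$. Non-uniqueness for rough shear flows was obtained in \cite{Sz} and, for lacunary shears, in the recent work \cite{CZZ}. These results do not control the flow map. To our knowledge, solvability of \eqref{e:euler} for arbitrary $g$ was not known in any class of weak solutions.

Our scheme shares some features with that of \cite{DRS}. There, both the gluing step and the perturbation step are confined to a time interval and leave the subsolution untouched outside it. This makes it possible to carry a prescribed datum through the whole iteration, and the wild datum is itself a product of the scheme, as is our $v_*$. Here the prescribed datum is a configuration: each stage acts on short time intervals, and at the end of each of them every particle is back where it would have been without that stage. Three difficulties arise.
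\begin{itemize}
\item An oscillatory perturbation displaces particles by many wavelengths, and this has to be undone exactly. We use waves which, in Lagrangian coordinates, are a fixed vector field times a function of time with zero integral.
\item Such waves only produce stresses of a rigid product form, and gluing exact solutions as in \cite{Is} does not preserve the final configuration. We replace it by an iteration on the group which imposes two moment conditions in time, one for the velocity and one for the position. The use of a Newton-type iteration to separate directions in time is taken from \cite{GR}; see also \cite{CL}.
\item The waves must carry the missing energy at all times, although each of them has to change sign. We pass the energy between shear waves living in disjoint slabs. This is a substitute for the squiggling stripes of \cite{BDSV}.
\end{itemize}
Perturbing by composition with volume-preserving maps was used, for a different purpose, in the topology-preserving schemes of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP1,EPP2}. The proof below is self-contained and uses no earlier convex integration theorem.

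Section \ref{s:prel} collects identities and fixes the cut-off functions. In Section \ref{s:sub} we define subsolutions, state the main proposition and deduce the results above. Section \ref{s:guide} introduces the parameters. The gluing and perturbation steps occupy Sections \ref{s:glue} and \ref{s:pert}, and the iteration is carried out in Section \ref{s:iter}.

\section{Preliminary results}\label{s:prel}

\subsection{Notation}
We set $\T^d=\R^d/(2\pi\Z)^d$ and identify maps isotopic to the identity with their lifts. The norm $\|f\|_m$ is the supremum in time of the spatial $C^m$ norm. We use the conventions $(\nabla y)^{ij}=\partial_jy^i$ and $(\dv M)^i=\partial_jM^{ij}$. The standard basis of $\R^d$ is $\be_1,\dots,\be_d$, the Leray projection is $\PP$, and
\[
\E(v)=\partial_tv+\dv(v\otimes v).
\]
If $\dv v=0$ and $\PP\E(v)=\PP\dv M$, then
\begin{equation}\label{e:energyid}
\tfrac{d}{dt}\av{|v|^2}=-2\av{M:\nabla v}.
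\end{equation}

\subsection{Push-forwards}
For a volume-preserving diffeomorphism $F$, a vector field $y$ and a matrix field $M$, let
\[
F_*y=(\nabla F\,y)\circ F^{-1},\qquad F_*M=(\nabla F\,M\,\nabla F^T)\circ F^{-1}.
\]
The map $F_*$ preserves divergence-free vector fields, and
\begin{equation}\label{e:piola}
\dv F_*\Omega=F_*\dv\Omega\qquad\text{for antisymmetric }\Omega .
\end{equation}
The \emph{velocity} of a path $X_t$ of diffeomorphisms is $\partial_tX_t\circ X_t^{-1}$. If $X$ and $X'$ have velocities $u$ and $u'$, then $X\circ X'$ has velocity $u+X_*u'$. Moreover, with $L_uy=u\cdot\nabla y-y\cdot\nabla u$,
\begin{equation}\label{e:lie}
(\partial_t+L_u)X_*y=X_*\partial_ty .
\end{equation}
We write $\exp(V)$ for the time-one flow of an autonomous field $V$. By Duhamel's formula, the velocity of $t\mapsto\exp(V_t)$ is
\begin{equation}\label{e:dexp}
\int_0^1\exp(sV_t)_*\partial_tV_t\,ds .
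\end{equation}
Finally, let $\dv v=0$ and $y=\dv\Omega$ with $\Omega$ antisymmetric. Then $y\cdot\nabla v=\dv(\nabla v\,\Omega)$, and therefore
\begin{equation}\label{e:expand}
\begin{split}
\E(v+y)&=\E(v)+(\partial_t+L_v)y+\dv(2\nabla v\,\Omega+y\otimes y),\\
\av{|v+y|^2}&=\av{|v|^2}-2\av{\nabla v:\Omega}+\av{|y|^2}.
\end{split}
\end{equation}

\subsection{The operators $\mathcal A$ and $\mathcal S$}
Given a matrix field $M$, let $f=\Delta^{-1}\PP\dv M$ and set
\[
\mathcal AM=\nabla f-\nabla f^T,\qquad \mathcal SM=\nabla f+\nabla f^T .
\]
These are Fourier multipliers of order zero, with antisymmetric and symmetric values respectively. They vanish on the kernel of $\PP\dv$, and
\[
\dv\mathcal AM=\dv\mathcal SM=\PP\dv M .
\]

\subsection{Directions and cut-off functions}\label{ss:cut}
Let $\Lambda$ consist of the vectors $\be_i$ and $(\be_i\pm\be_l)/\sqrt2$, $i<l$. The matrices $\xi\otimes\xi$, $\xi\in\Lambda$, span the symmetric matrices, and their sum is $d\,\Id$. For each $\xi\in\Lambda$ fix $k_\xi\in\Z^d\setminus\{0\}$ orthogonal to $\xi$.

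Fix smooth periodic functions $\varphi_0,\varphi_1,\varphi_2$ of $x_2$ with pairwise disjoint supports and $\av{\varphi_i^2}=1$. Fix also smooth periodic functions $\psi_1,\psi_2$ of $x_2$ such that
\[
\psi_1^2+\psi_2^2=1,\qquad \supp\psi_\iota\cap\supp\varphi_\iota=\emptyset\quad(\iota=1,2).
\]
We shall use four \emph{energy modes} $i\in\{0,1,2,3\}$ and a finite set of \emph{control modes} $j=(\xi,\iota,\pm)\in\Lambda\times\{1,2\}\times\{+,-\}$. The next lemma fixes the times at which they act.

\begin{lemma}\label{l:time}
There are smooth functions $F_i,B_i,\chi_j$ on $[0,1]$ and closed intervals $I_i,I_j$ with the following properties.
\begin{enumerate}
\item[(i)] $\sum_iF_i^2=1$, with $F_0=1$ near $0$ and $F_3=1$ near $1$. The $B_i$ and $\chi_j$ vanish near $0$ and $1$.
\item[(ii)] $\int F_i=0$, $\int B_i=1$, $F_iB_i=0$, $\int\chi_j=0$ and $\int\chi_j^2=1$.
\item[(iii)] $F_i$ and $B_i$ are supported in $I_i$, and $\chi_j$ is supported in $I_j$. Two different intervals meet only if they are $I_i$ and $I_{i+1}$, or $I_{(\xi,\iota,\pm)}$ and $I_\iota$.
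\item[(iv)] Let $t_j=\int t\chi_j^2\,dt$. Then $t_{(\xi,\iota,+)}\neq t_{(\xi,\iota,-)}$, and the sum of these two numbers does not depend on $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_0,\dots,p_3$ be the standard basis of $\R^4$. Let $(F_0,\dots,F_3)$ be a smooth curve in the unit sphere which rests successively at
\[
p_0,\quad p_1,\quad -p_0,\quad -p_1,\quad p_2,\quad -p_3,\quad -p_2,\quad p_3
\]
and moves between consecutive points along a quarter circle. If the moves are short enough, the two resting times at $\pm p_i$ can be adjusted, keeping their sum, so that $\int F_i=0$. Let $I_i$ be the convex hull of $\supp F_i$. Take for $B_0,B_1,B_2,B_3$ bump functions supported inside the rests at $p_1,-p_0,-p_3,-p_2$, respectively.

The interior of the rest at $-p_1$ meets only $I_1$, and the interior of the rest at $p_2$ meets only $I_2$. Place disjoint intervals $I_{(\xi,1,\pm)}$ in the former and $I_{(\xi,2,\pm)}$ in the latter. Choose them, and the $\chi_j$, so that $\chi_{(\xi,\iota,+)}$ and $\chi_{(\xi,\iota,-)}$ are mirror images about the midpoint of the rest.
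\end{proof}

\section{Subsolutions and proofs of the main results}\label{s:sub}

\begin{definition}
A \emph{subsolution} on $[0,T]$ is a pair $(u,R)$ of a divergence-free vector field of zero mean and a matrix field such that
\[
\PP\E(u)=\PP\dv R .
\]
As functions of time with values in $C^\infty(\T^d)$, we require $u$ to be continuous and piecewise $C^1$, and $R$ to be piecewise continuous. The flow of $u$ starting from the identity at $t=0$ is denoted by $X^u$.
\end{definition}

We ask neither symmetry nor a sign of $R$. The role usually played by its trace is taken by the gap between the prescribed energy and $\av{|u|^2}$. The main proposition says that a small subsolution can be turned into a solution with the same final configuration.

\begin{proposition}\label{p:main}
Let $d,\beta,\sigma,\eta$ be as in Theorem \ref{t:universal}. There are $K\in\mathbb N$, $c>0$ and a nonzero shear flow $v_*=(f(x_2),0,\dots,0)\in C^\beta$ of zero mean such that the following holds. Let $T\geq1$ and let $(u,R)$ be a subsolution on $[0,T]$ with
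\[
u(0)=u(T)=0,\qquad \|u\|_K+\|\partial_tu\|_{K-1}+\|R\|_0\leq c .
\]
Let $e\in C^1([0,T])$ satisfy $e(0)=\av{|v_*|^2}$ and $|e-e(0)|+|e'|\leq c$. Then there is a Lagrangian solution of class $(\beta,\sigma)$ with $\av v=0$ and
\[
v(0)=v_*,\qquad X_T=X^u_T,\qquad \av{|v(t)|^2}=e(t),\qquad \|X-X^u\|_0\leq\eta .
\]
If $e(T)=e(0)$, then $v(T)=v_*$.
\end{proposition}

It is proved in Section \ref{s:iter}.

\begin{proof}[Proof of Theorem \ref{t:universal}]
Let $U(x,s)$ be the velocity of $\Phi$, and set
\[
u(x,t)=T^{-1}U(x,t/T),\qquad R(x,t)=T^{-2}\big(\nabla\Delta^{-1}\partial_sU+U\otimes U\big)(x,t/T).
\]
This is a subsolution with $X^u_t=\Phi_{t/T}$. For large $T$ it satisfies the assumptions of Proposition \ref{p:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Join $\id$ to $g$ by an isotopy $G_s$ which is stationary near $s=0,1$. Let $m(s)$ be the integral over $[0,s]$ of its mean velocity, and put $m=m(1)$. Then $\Phi_s=G_s-m(s)$ has velocity of zero mean. For all large $T$, Theorem \ref{t:universal} gives a solution $(v',X')$ of zero mean and constant energy with $X'_T=g-m$. The pair
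\[
v(x,t)=m+Tv'(x-tm,Tt),\qquad X_t=X'_{Tt}+tm
\]
is a Lagrangian solution on $[0,1]$ with $X_1=g$. Its energy $|m|^2+T^2\av{|v_*|^2}$ takes all large values as $T$ varies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unique}]
We use the commutator argument of \cite{CET}. For smooth $f$, the functions $\theta=f\circ X^{-1}$ and $\theta'=f\circ X'^{-1}$ are bounded in $C^\sigma$. They solve $\partial_t\theta+\dv(v\theta)=0$ weakly, because the flows preserve volume. Denoting mollification at scale $\ell$ by a subscript, we have
\[
\tfrac d{dt}\av{\theta_\ell\theta'_\ell}=\av{((v\theta)_\ell-v_\ell\theta_\ell)\cdot\nabla\theta'_\ell}+\av{((v\theta')_\ell-v_\ell\theta'_\ell)\cdot\nabla\theta_\ell}.
\]
The right-hand side is bounded by $C\ell^{\beta+2\sigma-1}$. Hence $\av{\theta\theta'}=\av{f^2}=\av{\theta^2}=\av{\theta'^2}$ at all times, so that $\theta=\theta'$. As $f$ is arbitrary, $X=X'$.
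\end{proof}

\section{Guide to the subsequent sections}\label{s:guide}

We construct a sequence of subsolutions $(u_q,R_q)$ whose flows all agree at time $T$. Fix $\hat\beta\in(0,1/3)$, and then $b\in(1,4/3)$, $\gamma>0$ and $K\in\mathbb N$ with
\begin{equation}\label{e:param}
2\gamma(b+1)<(b-1)\big(1-\hat\beta(2b+1)\big),\qquad \gamma<\hat\beta(b-1),\qquad \gamma K\geq100 .
\end{equation}
For a large integer $\lambda_0$ set
\[
\lambda_q=\lceil\lambda_0^{b^q}\rceil,\qquad \delta_q=\lambda_q^{-2\hat\beta}.
\]
We say that $(u_q,R_q)$ is \emph{of level $q$} if
\begin{align}
\|u_q\|_m&\leq\delta_q^{1/2}\lambda_q^{m+\gamma}&&(1\leq m\leq K),\label{e:H1}\\
\|\partial_tu_q\|_m&\leq\lambda_q^{m+3}&&(0\leq m\leq K-1),\label{e:H2}\\
\|R_q\|_0&\leq\delta_{q+1}\lambda_q^{-\gamma},\label{e:H3}\\
\big|e-\av{|u_q|^2}-\delta_{q+1}\big|&\leq\delta_{q+1}\lambda_q^{-\gamma}.\label{e:H4}
\end{align}

To pass to level $q+1$ we divide $[0,T]$, $T\geq1$, into intervals of equal length $\tau$, where
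\begin{equation}\label{e:tau}
\tfrac12\tau_*\leq\tau\leq\tau_*,\qquad \tau_*=\frac{\delta_{q+1}^{1/2}\lambda_{q+1}^{2\gamma}}{\delta_{q+2}\lambda_{q+1}} .
\end{equation}
Omitting the index $q$, we set
\[
\mu=\lambda_q^{1+\gamma},\qquad \eps=\lambda_q^{-\gamma/2},\qquad a=\mu\tau\delta_{q+1}^{1/2},\qquad h=\mu/\lambda_{q+1}.
\]
For large $\lambda_0$, \eqref{e:param} gives
\begin{equation}\label{e:ineq}
\tau\delta_q^{1/2}\lambda_q^{1+\gamma}\leq\eps^2,\qquad \tau\leq\delta_{q+1},\qquad \delta_{q+2}\leq\eps^2\delta_{q+1},\qquad \lambda_q^{-1}\leq h\leq a\leq\eps^2 .
\end{equation}
Indeed, up to a bounded factor $\tau\delta_q^{1/2}\lambda_q$ equals $\lambda_q^{2\gamma b-(b-1)(1-\hat\beta(2b+1))}$, which gives the first inequality. The others follow from it, from \eqref{e:param} and from
\begin{equation}\label{e:ah}
\frac ah=\tau\delta_{q+1}^{1/2}\lambda_{q+1}\in\big[\tfrac12,1\big]\cdot\lambda_{q+1}^{2\gamma}\frac{\delta_{q+1}}{\delta_{q+2}} .
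\end{equation}

On each interval $[t_0,t_0+\tau]$ we use the \emph{rescaled variables} $\mu x$ and $(t-t_0)/\tau$, and multiply velocities by $\mu\tau$ and stresses by $(\mu\tau)^2$. The Euler equations are unchanged, and the domain becomes $\mu\T^d\times[0,1]$. The energy $\delta_{q+1}$ becomes $a^2$ and the frequency $\lambda_{q+1}$ becomes $1/h$. The functions $\varphi_i,\psi_\iota$ are evaluated at $x_2/\mu$, without change of notation. Sections \ref{s:glue} and \ref{s:pert} are written in these variables.

From now on $A\lesssim B$ means $A\leq C(\log\lambda_q)^CB$. The constant $C$ may depend on $d,\hat\beta,b,\gamma,K$ and on the number of derivatives involved, but not on $\lambda_0$, $q$, $T$ or the subsolution. In rescaled variables we write
\[
f=O(\rho)\qquad\text{if }\|f\|_m\lesssim\rho\text{ for every }m\geq0 .
\]
Finitely many such factors are absorbed by any positive power of $\eps$ once $\lambda_0$ is large, and we use this without comment. The relation is preserved by spatial derivatives, and $O(\rho)O(\rho')=O(\rho\rho')$.

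\begin{lemma}\label{l:calc}
\begin{enumerate}
\item[(i)] The operators $\mathcal A$, $\mathcal S$ and $\Delta^{-1}\dv\dv$ preserve $O(\rho)$.
\item[(ii)] If $\nabla v=O(\eps^2)$, then the flow $F$ of $v$ between any two times in $[0,1]$ satisfies $\nabla F=\Id+O(\eps^2)$. Composition with, and push-forward by, $F$ preserve $O(\rho)$.
\item[(iii)] If $V=O(\rho)$ with $\rho\leq\eps$, and $|s|\leq1$, then $\exp(sV)-\id=O(\rho)$. If moreover $M=O(\rho')$, then $\exp(sV)_*M-M=O(\rho\rho')$.
\item[(iv)] Let $F$ be as in \textup{(ii)} with $\dv v=0$. If $N=O(\rho)$ and $\PP\dv N=0$, then $\PP\dv F_*N=\PP\dv N'$ for some $N'=O(\eps^2\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $\mathcal T$ be one of these operators and decompose $\mathcal Tf$ dyadically. On $\mu\T^d$ there are at most $C\log\mu$ blocks of frequency below $1$, each bounded by $C\|f\|_0$. The others sum to at most $C\|f\|_1$. Since $\mathcal T$ commutes with derivatives, $\|\mathcal Tf\|_m\lesssim\|f\|_{m+1}$.

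Statements (ii) and (iii) follow from the variational equations, Gr\"onwall's inequality and the chain rule. Note that (ii) involves no bound on $v$ itself.

For (iv), let $\pi=\Delta^{-1}\dv\dv N=O(\rho)$. The rows of $N-\pi\Id$ are divergence-free. Pushing each row forward as a vector field gives a matrix field $N_1$ with $\dv N_1=0$. By (ii),
\[
F_*N=N_1+(\pi\circ F^{-1})\Id+O(\eps^2\rho),
\]
and $\PP\dv$ annihilates the first two terms.
\end{proof}

\section{Localized gluing step}\label{s:glue}

The aim of this step is to bring the stress into a form which reversible waves can produce, without changing the velocity or the configuration at $t=0,1$.

Let $v$ be divergence-free, with flow $Y_t$ and $Y_0=\id$. Let $\alpha_j(x)$ and $r(t)$ be scalar functions. To each mode $n$ we attach a direction $\xi_n$, a wave vector $k_n$, a coefficient $c_n(x)$, a time profile $f_n(t)$ and a base time $s_n$, as follows.
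\begin{itemize}
\item For a control mode $j=(\xi,\iota,\pm)$: $\xi_j=\xi$, $k_j=k_\xi$, $c_j=\psi_\iota^2\alpha_j$, $f_j=\chi_j$ and $s_j=0$.
\item For an energy mode $i$: $\xi_i=\be_1$, $k_i=\be_2$ and
\[
f_i=rF_i-\kappa_iB_i,\qquad \kappa_i=\int_0^1rF_i\,dt .
\]
For $i=0,1,2$ we take $c_i=\varphi_i^2$ and $s_i=0$. For $i=3$ we take $c_3=\varphi_0^2$ and $s_3=1$.
\end{itemize}
Every $f_n$ is supported in $I_n$ and has zero integral. Mode $3$ will be continued by mode $0$ of the next time interval. With $Y^n_t=Y_t\circ Y_{s_n}^{-1}$ we define
\begin{equation}\label{e:S}
S=\sum_nf_n^2\,(Y^n_t)_*(c_n\,\xi_n\otimes\xi_n).
\end{equation}

\begin{proposition}[Gluing with fixed configurations]\label{p:glue}
Let $\bar v$ be a divergence-free field with flow $\bar Y$, and let $\Gamma(t)$ be continuous and piecewise $C^1$. Assume that
\begin{gather*}
\|\bar v\|_0\lesssim\mu\eps^2,\qquad \nabla\bar v=O(\eps^2),\qquad \PP\E(\bar v)=a^2\PP\dv\bar R,\qquad \bar R=O(\eps^2),\\
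\Gamma=1+O(\eps^2),\qquad \Gamma'=O(1).
\end{gather*}
Then there are $v,\alpha_j,r$ with the following properties.
\begin{enumerate}
\item[(a)] $v=\bar v$ at $t=0,1$, and $Y_t=\bar Y_t\circ\Theta_t$ with $\Theta_0=\Theta_1=\id$ and $\Theta^{\pm1}-\id=O(a^2)$.
\item[(b)] $v-\bar v$ has zero mean, $v-\bar v=O(a^2)$ and $\partial_t(v-\bar v)=O(\mu a^2)$.
\item[(c)] $\alpha_j=\eps+O(\eps^2)$, $r=1+O(\eps)$, $r'=O(1)$, and $r^2=\Gamma$ at $t=0,1$.
\item[(d)] $\PP(\E(v)+a^2\dv S)=a^2\PP\dv R$ with $R=O(\eps^K)$.
\item[(e)] $D:=\Gamma-a^{-2}\av{|v|^2-|\bar v|^2}-\av{\tr S}=O(\eps^K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We update the triple $(v,\alpha,r)$ in $K$ rounds. At each moment $S$ is given by \eqref{e:S}, while $R$ and $D$ denote the defects in (d) and (e). Throughout we shall have $\nabla v=O(\eps^2)$, $\alpha_j=O(\eps)$ and $r=1+O(\eps)$.

\subsection*{Step 1 - The initial triple}
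For an energy mode the tensor $c_i\,\be_1\otimes\be_1$ is divergence-free, since $c_i$ depends only on $x_2$. Lemma \ref{l:calc} therefore gives
\begin{equation}\label{e:null}
\begin{split}
\PP\dv\,(Y^i_t)_*(c_i\,\be_1\otimes\be_1)&=\PP\dv O(\eps^2),\\
\av{\tr\,(Y^i_t)_*(c_i\,\be_1\otimes\be_1)}&=1+O(\eps^2).
\end{split}
\end{equation}
We start from $v=\bar v$, $\alpha_j=0$, $r=1$. Then $f_i=F_i$, and \eqref{e:null} shows that $R,D=O(\eps^2)$.

Round number $\nu=0,\dots,K-1$ begins with $R,D=O(\rho)$, where $\rho=\eps^{\nu+1}$. We show in Steps 2--4 that it ends with $R,D=O(\eps\rho)$.

\subsection*{Step 2 - The moment conditions}
Write $R=Y_*\hat R$. Using a fixed linear right inverse of the map $(m_\xi)\mapsto\sum_\xi m_\xi\,\xi\otimes\xi$, decompose
\[
\mathcal S\int_0^1t^p\hat R\,dt=\sum_{\xi\in\Lambda}m^p_\xi(x)\,\xi\otimes\xi,\qquad p=0,1 .
\]
By Lemma \ref{l:time}(iv), for each $(\xi,\iota)$ the system
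\[
\sum_\pm\alpha^*_{(\xi,\iota,\pm)}=-m^0_\xi,\qquad \sum_\pm t_{(\xi,\iota,\pm)}\,\alpha^*_{(\xi,\iota,\pm)}=-m^1_\xi
\]
has a unique solution. It obeys the same $O$-bound as $R$, so $\alpha_j^*=O(\rho)$ and $\alpha_j^*=O(\eps^2)$ in every round. Set $\tilde\alpha_j=\alpha^*_j+\eps$ in round $0$, and $\tilde\alpha_j=\alpha^*_j$ in later rounds. Define
\[
M=\hat R+\sum_{j=(\xi,\iota,\pm)}\chi_j^2\,\psi_\iota^2\,\tilde\alpha_j\,\xi\otimes\xi=O(\rho).
\]
We claim that
\begin{equation}\label{e:moments}
\PP\dv\int_0^1t^pM\,dt=0,\qquad p=0,1 .
\end{equation}
Since $\psi_1^2+\psi_2^2=1$, the $\alpha_j^*$ contribute $-\mathcal S\int t^p\hat R\,dt$ to the integral. This cancels the contribution of $\hat R$ after applying $\PP\dv$. By Lemma \ref{l:time}(iv) and $\sum_\xi\xi\otimes\xi=d\,\Id$, the extra $\eps$ in round $0$ contributes a scalar function times $\Id$, whose divergence is a gradient. This proves \eqref{e:moments}.

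Let $Z$ be the antisymmetric field defined by
\[
\partial_t^2Z=-\mathcal AM,\qquad Z=\partial_tZ=0\quad\text{at }t=0 .
\]
Then $Z,\partial_tZ,\partial_t^2Z=O(\rho)$. By \eqref{e:moments}, $Z$ and $\partial_tZ$ vanish also at $t=1$.

\subsection*{Step 3 - The new mean flow}
Let $V_t=a^2\dv Z(t)$. We replace $\alpha_j$ by $\alpha_j+\tilde\alpha_j$, and $Y_t$ by $Y_t\circ\exp(V_t)$. The maps $Y_0$ and $Y_1$ are unchanged. By \eqref{e:dexp} and \eqref{e:piola}, the new velocity is $v+y$, where
\[
y=a^2\dv Y_*\tilde Z,\qquad \tilde Z=\int_0^1\exp(sV_t)_*\partial_tZ\,ds .
\]
In particular $y$ has zero mean and vanishes at $t=0,1$. When a time derivative falls on the map $\exp(sV_t)$, it produces a Lie derivative along a field which is $O(a^2\rho)$, again by \eqref{e:dexp}. Together with Lemma \ref{l:calc}(iii) this gives
\[
\tilde Z=O(\rho),\qquad \partial_t\tilde Z=\partial_t^2Z+O(a^2\rho^2).
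\]
From \eqref{e:lie}, \eqref{e:expand} and $a\leq\eps^2$ we obtain
\begin{align*}
\E(v+y)&=\E(v)+a^2\dv\big(Y_*\partial_t^2Z+O(\eps^2\rho)\big),\\
\av{|v+y|^2}&=\av{|v|^2}+O(a^2\eps^2\rho).
\end{align*}
By Lemma \ref{l:calc}(iii), the tensor $S$ changes by $Y_*(M-\hat R)+O(a^2\rho)$. The new stress defect is therefore
\[
Y_*(M-\mathcal AM)+O(\eps^2\rho).
\]
Since $\PP\dv(M-\mathcal AM)=0$, Lemma \ref{l:calc}(iv) allows us to replace it by a tensor which is $O(\eps^2\rho)$. The new energy defect, still called $D$, remains $O(\rho)$.

\subsection*{Step 4 - The energy}
We replace $r$ by $(r^2+D)^{1/2}$. This changes $r$ and each $\kappa_i$ by $O(\rho)$. We have $\kappa_i=O(\eps)$ because $\int F_i=0$, and $f_i^2=r^2F_i^2+\kappa_i^2B_i^2$ because $F_iB_i=0$. Hence $f_i^2$ changes by $DF_i^2+O(\eps\rho)$.

By \eqref{e:null} and $\sum_iF_i^2=1$, the average $\av{\tr S}$ changes by $D+O(\eps\rho)$. So the new energy defect is $O(\eps\rho)$. Again by \eqref{e:null}, the stress defect changes by $O(\eps^2\rho)$. The round is complete.

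\subsection*{Step 5 - Conclusion}
After $K$ rounds we have (d) and (e). The map $\Theta$ is the composition of the $K$ maps $\exp(V_t)$, which gives (a). In each round $y=O(a^2\rho)$ and $(\partial_t+L_v)y=O(a^2\rho)$. Since $\|v\|_0\lesssim\mu$, this gives (b).

Summing the increments gives $\alpha_j=\eps+O(\eps^2)$ and $r=1+O(\eps)$. At $t=0$ only mode $0$ contributes to $S$, at $t=1$ only mode $3$ does, and the corresponding map $Y^i_t$ is the identity. Thus $D=\Gamma-r^2$ at these times, and $r^2=\Gamma$ there from the first round on.

It remains to check that $r'=O(1)$ is preserved in Step 4, for which it suffices that $D'=O(1)$. By \eqref{e:energyid}, the derivatives of $a^{-2}\av{|v|^2}$ and $a^{-2}\av{|\bar v|^2}$ are $O(\eps^2)$. Moreover
\[
\av{\tr S}=\sum_nf_n^2\,\av{c_n|\nabla Y^n_t\,\xi_n|^2}
\]
has derivative $O(1)$, because $f_n'=O(1)$ and $\partial_t\nabla Y^n_t=O(\eps^2)$. Finally $\Gamma'=O(1)$ by assumption.
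\end{proof}

\section{Perturbation step}\label{s:pert}

\begin{proposition}\label{p:pert}
In the situation of Proposition \ref{p:glue} there is a divergence-free field $w$ of zero mean with the following properties, for every $m\geq0$.
\begin{enumerate}
\item[(a)] The flow of $v+w$ is $Y_t\circ\Psi_t$, where $\Psi_0=\Psi_1=\id$ and $\|\Psi^{\pm1}-\id\|_m\lesssim ah^{-m}$.
\item[(b)] $\|w\|_m\lesssim ah^{-m}$ and $\|\partial_tw\|_m\lesssim\mu ah^{-m-1}$.
\item[(c)] At $t=0,1$ we have $w=a(2\Gamma)^{1/2}\,h\,\partial_2\big(\varphi_0\sin(x_2/h)\big)\be_1$.
\item[(d)] $\PP\E(v+w)=\PP\dv R'$ with $\|R'\|_0\lesssim ah$.
\item[(e)] $\big|\av{|v+w|^2-|\bar v|^2}-a^2\Gamma\big|\lesssim ah$.
\end{enumerate}
\end{proposition}

\begin{proof}\hfill

\subsection*{Step 1 - The waves}
For each mode let $c_n^{1/2}$ denote $\psi_\iota\alpha_j^{1/2}$ or the corresponding $\varphi_i$. It is smooth and $O(1)$, since $\alpha_j=\eps(1+O(\eps))$. Define
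\[
A_n=\sqrt2\,c_n^{1/2}\,\frac{\xi_n\otimes k_n-k_n\otimes\xi_n}{|k_n|^2},\qquad \zeta_n=h\dv\big(A_n\sin(k_n\cdot x/h)\big).
\]
These fields are periodic because $\mu/h=\lambda_{q+1}$ is an integer. They are divergence-free and independent of time, and
\begin{equation}\label{e:zeta}
\zeta_n=\sqrt2\,c_n^{1/2}\xi_n\cos\theta+h\,(\dv A_n)\sin\theta,\qquad \theta=k_n\cdot x/h .
\end{equation}
We set
\[
w=a\sum_nf_n\,(Y^n_t)_*\zeta_n .
\]
By \eqref{e:piola} and \eqref{e:lie} there are antisymmetric fields $\Omega,\Omega'$ with
\begin{equation}\label{e:pot}
w=\dv\Omega,\qquad (\partial_t+L_v)w=\dv\Omega',\qquad \|\Omega\|_m+\|\Omega'\|_m\lesssim ah^{1-m}.
\end{equation}
Here we used $f_n,f_n'=O(1)$. This gives (b), while (c) follows from Lemma \ref{l:time}(i) and $r^2=\Gamma$ at $t=0,1$.

\subsection*{Step 2 - The flow}
Let $\hat\zeta_n=(Y_{s_n}^{-1})_*\zeta_n$, so that $w=Y_*\big(a\sum_nf_n\hat\zeta_n\big)$. The flow of $v+w$ is then $Y_t\circ\Psi_t$, where $\Psi$ is the flow of $a\sum_nf_n\hat\zeta_n$.

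If $n\neq n'$ and $I_n\cap I_{n'}\neq\emptyset$, then $\hat\zeta_n$ and $\hat\zeta_{n'}$ have disjoint supports. By Lemma \ref{l:time}(iii), this is immediate from Section \ref{ss:cut} except for the pair $\{2,3\}$. For that pair, note that $\supp\varphi_0$ and $\supp\varphi_2$ are at distance comparable to $\mu$, whereas $\|Y_1-\id\|_0\lesssim\mu\eps^2$.

Since $\int_0^tf_n=0$ for $t\notin I_n$, it follows that
\[
\Psi_t=\prod_n\exp\Big(a\Big(\int_0^tf_n\Big)\hat\zeta_n\Big),
\]
where at each time the nontrivial factors have disjoint supports. In particular $\Psi_1=\id$.

A direct use of Gr\"onwall's inequality would bound $\nabla\Psi$ only by an exponential of $a/h$. Instead we use $k_n\cdot\xi_n=0$. Along a trajectory of $\zeta_n$, the phase $\theta=k_n\cdot x/h$ satisfies
\[
\dot\theta=(k_n\cdot\dv A_n)\sin\theta .
\]
Together with \eqref{e:zeta}, this is an autonomous system for $(x,\theta)\in\mu\T^d\times\T^1$ whose vector field is $O(1)$. For $|s|\lesssim a$ its time-$s$ flow is $\id+O(a)$, as in Lemma \ref{l:calc}(iii). Substituting $\theta=k_n\cdot x/h$ in the initial condition, we get
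\[
\|\exp(s\zeta_n)-\id\|_m\lesssim ah^{-m}.
\]
Conjugation by $Y_{s_n}$ preserves this bound, and (a) follows.

\subsection*{Step 3 - The new stress}
Let $b_n=(Y^n_t)_*(\sqrt2\,c_n^{1/2}\xi_n)$ and $\phi_n=k_n\cdot(Y^n_t)^{-1}$. Then $b_n=O(1)$, $\nabla\phi_n=k_n+O(\eps^2)$ and $b_n\cdot\nabla\phi_n=0$. At each time the summands of $w$ have disjoint supports. Hence \eqref{e:zeta} and \eqref{e:S} give
\begin{equation}\label{e:ww}
w\otimes w=a^2S+\frac{a^2}2\sum_nf_n^2\,b_n\otimes b_n\cos(2\phi_n/h)+Q,\qquad \|Q\|_0\lesssim a^2h .
\end{equation}
By orthogonality,
\[
\dv\big(b_n\otimes b_n\cos(2\phi_n/h)\big)=\dv(b_n\otimes b_n)\cos(2\phi_n/h).
\]
For any vector field $G$ and $\phi=\phi_n$ we have
\[
Ge^{2i\phi/h}=\dv\big(hHe^{2i\phi/h}\big)-h(\dv H)e^{2i\phi/h},\qquad H=\frac{G\otimes\nabla\phi}{2i|\nabla\phi|^2}.
\]
Apply this $K$ times, starting from $G=\dv(b_n\otimes b_n)$. We obtain the divergence of a tensor of size $\lesssim h$, plus a remainder of zero mean and size $\lesssim h^K$. On $\mu\T^d$ the operator $\nabla\Delta^{-1}$ has norm at most $C\mu$ on bounded functions, and $\mu h^K\leq h$. Therefore $\dv(w\otimes w-a^2S)$ is the divergence of a tensor of size $\lesssim a^2h$.

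By \eqref{e:expand} and \eqref{e:pot},
\[
\E(v+w)=\E(v)+a^2\dv S+\dv\big(\Omega'+2\nabla v\,\Omega\big)+\dv(w\otimes w-a^2S).
\]
Now (d) follows from Proposition \ref{p:glue}(d), since $\eps^K\leq h$.

\subsection*{Step 4 - The energy}
Take the trace of \eqref{e:ww} and integrate by parts once in the oscillatory term. This gives $|\av{|w|^2}-a^2\av{\tr S}|\lesssim a^2h$. Also $|\av{\nabla v:\Omega}|\lesssim ah$. Thus (e) follows from \eqref{e:expand} and Proposition \ref{p:glue}(e).
\end{proof}

\section{From subsolutions to solutions}\label{s:iter}

We now return to the original variables.

\begin{proof}[Proof of Proposition \ref{p:main}]\hfill

\subsection*{Step 1 - Parameters and the inductive claim}
Choose $\hat\beta\in(\beta,1/3)$ with $\sigma+2\hat\beta<1$. Then choose $b$ close to $1$, $\gamma$ small and $K$ large, so that \eqref{e:param} holds and
\begin{equation}\label{e:final}
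\beta+\gamma<\hat\beta,\qquad \sigma+2\hat\beta+\omega<1,\qquad\text{where }\omega:=2\hat\beta(b-1)+\frac{4\gamma b}{b-1}.
\end{equation}
Put
\[
N_q=\lambda_{q+1}^{3\gamma}\frac{\delta_{q+1}}{\delta_{q+2}},\qquad W_q=\frac{\sqrt2}{\lambda_q}\,\partial_2\big(\varphi_0(x_2)\sin(\lambda_qx_2)\big)\be_1 .
\]
Assume $|e'|\leq1$. We claim that, if $\lambda_0$ is large, every subsolution $(u_q,R_q)$ of level $q$ has a successor $(u_{q+1},R_{q+1})$ of level $q+1$ such that
\begin{gather}
X^{u_{q+1}}_t=\Xi_t\circ X^{u_q}_t,\qquad \Xi_0=\Xi_T=\id,\label{e:C1}\\
\|\nabla\Xi^{\pm1}\|_0\leq N_q,\qquad \|\Xi^{\pm1}-\id\|_0\leq N_q/\lambda_{q+1},\label{e:C2}\\
\|u_{q+1}-u_q\|_m\leq\tfrac12\delta_{q+1}^{1/2}\lambda_{q+1}^{m+\gamma}\qquad(0\leq m\leq K),\label{e:C3}
\end{gather}
and, for $t\in\{0,T\}$,
\begin{equation}\label{e:C4}
u_{q+1}(t)=u_q(t)+\big(e(t)-\delta_{q+2}-\av{|u_q(t)|^2}\big)^{1/2}W_{q+1}.
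\end{equation}
In \eqref{e:C2} matrices carry the operator norm. Steps 2--4 prove the claim.

\subsection*{Step 2 - Mollification}
Let $\Pi$ be a smooth Fourier cut-off which equals $1$ on frequencies $|k|\leq\mu$ and vanishes for $|k|\geq2\mu$. Then $\|f-\Pi f\|_m\leq C\mu^{m-l}\|f\|_l$ for $m\leq l\leq K$. Write
\[
u_q=\bar u+z,\qquad \bar u=\Pi u_q .
\]
Since $(\lambda_q/\mu)^K\leq\lambda_q^{-100}$, the bounds \eqref{e:H1} and \eqref{e:H2} give
\begin{equation}\label{e:z}
\|z\|_m\lesssim\mu^m\lambda_q^{-95}\quad(m\leq K),\qquad \|\partial_tz\|_m\lesssim\mu^m\lambda_q^{-95}\quad(m\leq K-1).
\end{equation}
We have
\[
\PP\E(\bar u)=\PP\dv\big(\Pi R_q+\bar u\otimes\bar u-\Pi(u_q\otimes u_q)\big).
\]
The tensor in brackets has frequencies at most $4\mu$. The difference of its last two terms is $\lesssim\lambda_q^{-90}$ in the supremum norm, by \eqref{e:z} and the estimate for $\Id-\Pi$ applied to $u_q\otimes u_q$. By \eqref{e:H3} the whole tensor is thus $\lesssim\eps^2\delta_{q+1}$.

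Fix one of the time intervals of length $\tau$, and let $\bar v$ be $\bar u$ in rescaled variables. By \eqref{e:H1}, \eqref{e:ineq} and Bernstein's inequality, $\bar v$ satisfies the assumptions of Proposition \ref{p:glue}. We take
\[
\Gamma=\delta_{q+1}^{-1}\big(e-\delta_{q+2}-\av{|u_q|^2}\big).
\]
Then $\Gamma=1+O(\eps^2)$ by \eqref{e:H4} and \eqref{e:ineq}. By \eqref{e:energyid}, its derivative in rescaled time is at most
\[
\tau\delta_{q+1}^{-1}\big(1+C\|R_q\|_0\|u_q\|_1\big)\leq C .
\]

\subsection*{Step 3 - Gluing and perturbation}
Apply Propositions \ref{p:glue} and \ref{p:pert}. Let $u'$ be $v+w$ in the original variables, and let $\Xi$ be, in the original variables, the map
\[
Y_t\circ\Psi_t\circ\bar Y_t^{-1}=\bar Y_t\circ\Theta_t\circ\Psi_t\circ\bar Y_t^{-1}.
\]
It is volume-preserving and equals the identity at both ends of the interval. In rescaled variables we have
\begin{equation}\label{e:Xi}
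\|\Xi^{\pm1}-\id\|_0\lesssim a,\qquad \|\nabla\Xi^{\pm1}\|_0\lesssim a/h,\qquad \|\nabla^m\Xi^{\pm1}\|_0\lesssim h^{-m}\quad(m\geq1).
\end{equation}
With \eqref{e:ah} this gives \eqref{e:C2}.

Undoing the scaling, and using $1/\tau\leq\delta_{q+1}^{1/2}\lambda_{q+1}$, we find
\begin{equation}\label{e:uprime}
\|u'-\bar u\|_m\lesssim\delta_{q+1}^{1/2}\lambda_{q+1}^m,\qquad \|\partial_t(u'-\bar u)\|_m\lesssim\lambda_{q+1}^{m+2}.
\end{equation}
The error $ah$ of Proposition \ref{p:pert} becomes $\delta_{q+1}h/a\leq2\delta_{q+2}\lambda_{q+1}^{-2\gamma}$. So $\PP\E(u')=\PP\dv R'$, where
\begin{equation}\label{e:Rprime}
\|R'\|_0+\big|\av{|u'|^2-|\bar u|^2}-\delta_{q+1}\Gamma\big|\lesssim\delta_{q+2}\lambda_{q+1}^{-2\gamma}.
\end{equation}

\subsection*{Step 4 - Restoring the high frequencies}
Discarding $z$ would change the final configuration. We therefore define
\[
u_{q+1}=u'+\tilde z,\qquad \tilde z=\Xi_*z .
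\]
The velocity of the path $\Xi$ is $u'-\Xi_*\bar u$. Hence $u_{q+1}$ is the velocity of $\Xi\circ X^{u_q}$.

At both ends of the interval $\tilde z=z$ and $v=\bar v$. By Proposition \ref{p:pert}(c), formula \eqref{e:C4} holds at every point of the partition of $[0,T]$, from either side. The pieces therefore fit together to a field which is continuous in time, and \eqref{e:C1} holds. Since $z$ is the divergence of an antisymmetric field, so is $\tilde z$. Thus $u_{q+1}$ is divergence-free with zero mean.

The map $\Xi$ was built from $\bar u$, so all its derivatives are controlled and no derivative of $z$ is lost. Indeed, by \eqref{e:Xi} and the chain rule, a field $y$ with $\|y\|_l\lesssim\mu^lA$ for $l\leq m$ satisfies $\|\Xi_*y\|_m\lesssim h^{-1}\lambda_{q+1}^mA$. By \eqref{e:lie},
\[
(\partial_t+L_{u'})\tilde z=\Xi_*(\partial_t+L_{\bar u})z .
\]
We also have $\|\bar u\|_m\lesssim\lambda_q\mu^m$, $\|u'\|_m\lesssim\lambda_q\lambda_{q+1}^m$ and $b<4/3$. Hence \eqref{e:z} yields
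\begin{equation}\label{e:ztilde}
\|\tilde z\|_m\lesssim\lambda_{q+1}^m\lambda_q^{-90}\quad(m\leq K),\qquad \|\partial_t\tilde z\|_m\lesssim\lambda_{q+1}^m\lambda_q^{-90}\quad(m\leq K-1).
\end{equation}

Set
\[
R_{q+1}=R'+\nabla\Delta^{-1}\partial_t\tilde z+u'\otimes\tilde z+\tilde z\otimes u'+\tilde z\otimes\tilde z .
\]
Then $(u_{q+1},R_{q+1})$ is a subsolution. Since
\[
u_{q+1}-u_q=(u'-\bar u)+\tilde z-z,
\]
the bounds \eqref{e:z}, \eqref{e:uprime} and \eqref{e:ztilde} give \eqref{e:C3}, and also \eqref{e:H1} and \eqref{e:H2} at level $q+1$. The contributions of $z$ and $\tilde z$ to the stress and to the energy are $\lesssim\lambda_q^{-80}$, which is smaller than $\delta_{q+2}\lambda_{q+1}^{-2\gamma}$. So \eqref{e:Rprime} and the definition of $\Gamma$ give \eqref{e:H3} and \eqref{e:H4} at level $q+1$. In each case a spare power of $\lambda_{q+1}$ absorbs the implicit constant. The claim is proved.

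\subsection*{Step 5 - Convergence}
Fix $\lambda_0$ so large that the claim holds and $\sum_qN_q/\lambda_{q+1}\leq\eta$. This is possible because $N_q\leq C\lambda_{q+1}^\omega$ and $\omega<1$. Let
\[
c=\tfrac12\delta_1\lambda_0^{-\gamma}.
\]
If $e(0)=\delta_1$, the assumptions of the proposition imply that $(u_0,R_0)=(u,R)$ is of level $0$. We obtain a sequence $(u_q,R_q)$.

By \eqref{e:C3}, interpolation and \eqref{e:final}, $u_q$ converges in $C([0,T];C^\beta)$ to a field $v$ of zero mean. By \eqref{e:H3} it is a weak solution of the Euler equations, and by \eqref{e:H4} its energy is $e$.

Write $X_q=X^{u_q}$, and let $L_0\geq1$ bound $\|\nabla X_0^{\pm1}\|_0$. By \eqref{e:C1} and \eqref{e:C2},
\[
\|\nabla X_{q+1}^{\pm1}\|_0\leq L_{q+1},\qquad \|X_{q+1}^{\pm1}-X_q^{\pm1}\|_0\leq L_{q+1}/\lambda_{q+1},
\]
where
\[
L_{q+1}:=L_0\prod_{l=0}^qN_l=L_0\,\frac{\delta_1}{\delta_{q+2}}\prod_{l=1}^{q+1}\lambda_l^{3\gamma}\leq CL_0\lambda_{q+1}^{2\hat\beta+\omega}.
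\]
Interpolation gives
\[
\|X_{q+1}^{\pm1}-X_q^{\pm1}\|_{C^\sigma}\leq CL_0\lambda_{q+1}^{\sigma+2\hat\beta+\omega-1},
\]
which is summable by \eqref{e:final}. Hence $X_q$ and $X_q^{-1}$ converge in $C([0,T];C^\sigma)$ to mutually inverse volume-preserving maps $X$ and $X^{-1}$. Passing to the limit in the integral equation for $X_q$, we see that $(v,X)$ is a Lagrangian solution of class $(\beta,\sigma)$. By \eqref{e:C1} all the $X_q$ agree at time $T$, so $X_T=X^u_T$. By \eqref{e:C2}, $\|X-X^u\|_0\leq\sum_qN_q/\lambda_{q+1}\leq\eta$.

Finally, $u_0(0)=0$ and $e(0)=\delta_1$. The recursion \eqref{e:C4} then determines all the $u_q(0)$, independently of $u$, $R$, $T$ and the other values of $e$. Their limit $v_*$ is a $C^\beta$ shear flow of the required form, with zero mean and $\av{|v_*|^2}=\delta_1$. If $e(T)=e(0)$, the same recursion holds at $t=T$, and so $v(T)=v_*$.
\end{proof}

\end{document}
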